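# Convergence of the physical viscous approximation on the half-line, and applications to the Navier–Stokes and MHD equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider mixed hyperbolic-parabolic systems of conservation laws on the half-line, with initial and boundary data of small total variation, regularized at the viscous scale. We prove total variation and $L^1$ stability estimates that are global in time and uniform in the viscosity. We deduce that the whole family of viscous solutions converges as the viscosity vanishes. No genuine nonlinearity is assumed, and the boundary may be characteristic for both the viscous and the inviscid system. The result covers the heat-conducting Navier–Stokes equations and the MHD equations in Eulerian coordinates, with a boundary velocity that may change sign any number of times. For constant data the limit is the solution of the boundary Riemann problem constructed by Bianchini and Spinolo.

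## 1. Introduction and main results

We study the limit $\varepsilon\to0^+$ of
$$u^\varepsilon_t+f(u^\varepsilon)_x=\varepsilon\big(D(u^\varepsilon)u^\varepsilon_x\big)_x,\qquad t>0,\ x>0,\tag{1.1}$$
where $u^\varepsilon\in\mathbb R^N$ and the viscosity matrix $D$ may be singular. The formal limit is
$$u_t+f(u)_x=0.\tag{1.2}$$

Because of boundary layers, the limit depends on $D$; see Gisclon [Gi]. For constant data, Bianchini and Spinolo [BS1, BS2] constructed the expected limit. The paper [BS2] includes the *doubly characteristic* case, in which the boundary is characteristic for both (1.1) and (1.2). For a fluid, this is the case of a boundary velocity close to zero. Ancona, Marson and Spinolo [AMS] later constructed global $BV$ solutions of (1.2) with the corresponding boundary condition, for genuinely nonlinear or linearly degenerate fields. Both [BS2] and [AMS] state the convergence of (1.1) as an open problem. This is the problem we address.

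The closest convergence results are the following.

- For $D=I$, the Cauchy problem was solved by Bianchini and Bressan [BB]. Boundaries were treated by Ancona and Bianchini [AB] and, for triangular systems, by Spinolo [Sp].
- Haspot and Jana [HJ] treat the Cauchy problem when $D$ is invertible and commutes with $Df$.
- For more general viscosities, convergence near a boundary is known while the inviscid solution is smooth; see [Gi, GR, Ro].
- For the barotropic Navier–Stokes equations, Chen, Kang and Vasseur [CKV] proved convergence to small $BV$ solutions on the line. Meng and Vasseur extended this to an impermeable wall [MV1] and to constant subsonic outflow [MV2]. These works allow large finite energy perturbations, which we do not. They give no uniform $BV$ bound.

Our hypotheses are stated in §2.1. They require a convex entropy that symmetrizes the viscosity, strict hyperbolicity, and the Kawashima–Shizuta condition, near a state $u^*$. They also require that the components which do not diffuse are transported with a common velocity $\alpha$, depending only on the parabolic variables. The boundary condition is that of [BS2]: the parabolic variables are always prescribed, and the others are prescribed when $\alpha>0$.

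We measure the data $(u_0,u_b)$ by their *$\varepsilon$-size*, defined in §2.2. If $BV$ data are mollified at scale $\varepsilon$, the $\varepsilon$-size is at most a constant times
$$\|u_0-u^*\|_{L^\infty}+\|u_b-u^*\|_{L^\infty}+\operatorname{TotVar}u_0+\operatorname{TotVar}u_b .$$

**Theorem 1.1.** *Assume Hypotheses 1, 2 and 3. There are $\delta_*,L>0$ with the following property. For every $\varepsilon>0$ and all data of $\varepsilon$-size at most $\delta_0\le\delta_*$, problem (1.1), (2.2) has a unique global regular solution. For all $s,t\ge0$,*
$$\|u^\varepsilon(t)-u^*\|_{L^\infty}+\operatorname{TotVar}u^\varepsilon(t)\le L\delta_0,\qquad\|u^\varepsilon(t)-u^\varepsilon(s)\|_{L^1}\le L\delta_0|t-s|,\tag{1.3}$$
*and $(u^\varepsilon(t),u_b(t+\cdot))$ has $\varepsilon$-size at most $L\delta_0$. Any two such solutions satisfy*
$$\|u^\varepsilon(t)-u'^{\,\varepsilon}(t)\|_{L^1}\le L\big(\|u_0-u_0'\|_{L^1}+\|u_b-u_b'\|_{L^1(0,t)}+\varepsilon\delta_0\big).\tag{1.4}$$

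**Theorem 1.2.** *Assume the same hypotheses, and decrease $\delta_*$ if necessary. Let $(u_0^\varepsilon,u_b^\varepsilon)$ have $\varepsilon$-size at most $\delta_*$ and converge in $L^1_{\rm loc}$ to $(u_0,u_b)$. Then the whole family $u^\varepsilon$ converges in $C([0,T];L^1_{\rm loc})$, for every $T$, to an entropy solution $u$ of (1.2). The limit depends only on $(u_0,u_b)$. It satisfies (1.3), and (1.4) with $\varepsilon=0$.*

**Theorem 1.3.** *Assume in addition the hypotheses of [BS2, Theorem 1.1], and decrease $\delta_*$ if necessary.*

*a) If $u_0$ and $u_b$ are constant, then $u$ is the solution of the boundary Riemann problem constructed in [BS2].*

*b) For general data and a.e. $t$, there is a state $\underline u$ such that $f(\underline u)=f(u(t,0^+))$ and the jump from $\underline u$ to $u(t,0^+)$ is Liu admissible. Moreover, a boundary layer with boundary datum $u_b(t)$ tends to $\underline u$ at infinity.*

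We comment on the scope of these statements.

- All three theorems apply to the Navier–Stokes and MHD equations in Eulerian coordinates, with or without resistivity. Inflow, outflow, walls and sonic boundaries are all allowed. In the doubly characteristic case the boundary may switch between inflow and outflow infinitely often.
- Theorems 1.1 and 1.2 do not use the construction of [BS2], nor Hypothesis 5 of that paper.
- Unlike [BS2], we treat only conservative systems, and our Hypothesis 2 is stronger than Hypothesis 4 there. It holds in all the examples of [BS2].
- The viscous data must be regular at scale $\varepsilon$. We do not obtain a rate of convergence.

Section 2 contains the hypotheses. In §3 we state estimates at the viscous scale, whose proofs are postponed to §9. In §4 we reduce the system to scalar equations, which we study in §5. The boundary is treated in §6. We prove Theorem 1.1 in §7, and Theorems 1.2 and 1.3 in §8.

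### 1.1. Proof outline

We rescale so that $\varepsilon=1$.

**Step 1.** In the doubly characteristic case the solution is not smooth. The density has layers of width $\alpha$, and it can jump when outflow turns into inflow. We show that the solution is nevertheless controlled by its mollification $U$.

**Step 2.** Up to terms localized near $x=0$ and $t=0$, the function $U$ solves a conservation law with viscosity $I$ and a nonlocal flux. We diagonalize the linearized flux exactly, in a Banach algebra of operators. The remaining coupling has the form of John's interaction terms [Jo] for hyperbolic systems. This step replaces the decomposition along traveling waves in [BB].

**Step 3.** The scalar equations so obtained need not satisfy a maximum principle. We prove that the *pair* formed by a solution and its flux satisfies an integrated Kato inequality. This yields analogues of the length, area and transversal estimates of [BB].

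**Step 4.** The boundary terms are bounded by the integral of $|u_t|$ near $x=0$ over all times. We estimate this integral by a compactness argument and a Liouville theorem for the constant coefficient problem.

**Step 5.** A subadditivity argument shows that the admissible jumps and boundary traces do not depend on the sequence $\varepsilon_n\to0$. Bressan's error formula [Br] then gives uniqueness of the limit.

### 1.2. Notation

Points of the plane are written $p=(t_p,x_p)$. We set $I_j=[j,j+1]$ and, for $p=(l,j)\in\mathbb Z^2$, $\square_p=[l,l+1]\times I_j$. The time $T$ is a positive integer, $\Omega=\{t\le T\}$, and only cells contained in $\Omega$ are used. The $L^1$ norm of a measure is its total variation.

Four small parameters $\eta,\nu,\kappa,\delta$ are chosen, in this order. The constants $c,C$, those implicit in $\lesssim$, and the decay rate $\gamma>0$ may change from line to line. They may depend on the parameters already chosen, but never on $\delta$ or $T$. The rate $\gamma$ does not depend on $\kappa$, and we take $\kappa\ll\gamma$.

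For a nonnegative sequence $c_p$ we write
$$\|c\|=\sum_pc_p,\qquad(\omega*c)_p=\sum_qe^{-\gamma|p-q|}c_q.$$
We often use the following *absorption* argument. If $c$ is bounded and $c\le\vartheta\,\omega*c+c'$ with $\vartheta$ small, then $c\lesssim\omega*c'$.

Finally, $[g]_p$ and $[g]_p^\infty$ denote the sums of the $L^1(\square_p)$ and $L^\infty(\square_p)$ norms of the $x$-derivatives of $g$ up to a fixed order. This order is initially 20. The proof loses fewer than ten derivatives in total, and we do not record the losses.

## 2. Hypotheses and formulation of the boundary condition

### 2.1. Hypotheses

All coefficients are smooth near $u^*$. We split $u=(\rho,m)$ and $f=(f_1,f_2)$. The component $\rho$ may be a vector, or may be absent.

**Hypothesis 1.** System (1.2) has an entropy $\mathcal U$ with positive definite Hessian. With $\theta=\nabla_m\mathcal U$, we have $D(u)u_x=(0,b(u)\theta_x)$, where $b$ is symmetric and positive definite.

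We can then use $(\rho,\theta)$ as coordinates, as in [KS]. The matrix $a=\partial m/\partial\theta$ is symmetric and positive definite.

**Hypothesis 2.** $f_1=\alpha(\theta)\rho+g(\theta)$ for a scalar function $\alpha$.

**Hypothesis 3.** The matrix $Df(u^*)$ has distinct eigenvalues $\lambda_1<\dots<\lambda_N$, and none of its eigenvectors lies in $\ker D(u^*)$.

These hypotheses are preserved by translations, by adding an affine function to $\mathcal U$, and by linear changes $(\rho,m)\mapsto(L_1\rho,L_2m+L_3\rho)$. We may therefore assume $u^*=0$, $f(0)=0$, $\theta(0)=0$ and $D^2\mathcal U(0)=I$. Then $u=(\rho,\theta)+O(|u|^2)$. Writing $H=\partial f_1/\partial\theta$, we have
$$A:=Df(0)=\begin{pmatrix}\alpha_*I&H_*\\H_*^t&A_2\end{pmatrix}=A^t,\qquad B:=D(0)=\begin{pmatrix}0&0\\0&b_*\end{pmatrix}.\tag{2.1}$$
By Hypothesis 3, $H_*^t$ is injective. Components indexed by $i=1,\dots,N$ refer to an orthonormal basis of eigenvectors of $A$. In this basis $\mu_i:=B_{ii}>0$.

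### 2.2. Boundary condition, solutions and data

Given $u_b$, with coordinates $(\rho_b,\theta_b)$, we impose
$$u(0,\cdot)=u_0,\qquad\theta(t,0)=\theta_b(t),\qquad\rho(t,0)=\rho_b(t)\ \text{ for a.e. $t$ with }\alpha(\theta_b(t))>0.\tag{2.2}$$

Let $\varepsilon=1$. As in Hoff's work on discontinuous solutions [Ho], we use an effective flux:
$$\pi=f_2-\alpha m,\qquad\Sigma=b\theta_x-\pi,\qquad\Phi=(\theta,\Sigma),\qquad W=(\rho,\theta,\Sigma).$$
Then (1.1) becomes
$$\theta_x=P(W),\qquad a\theta_t-\Sigma_x=Q(W),\qquad\rho_t+\alpha\rho_x=R(W),\tag{2.3}$$
where
$$P=b^{-1}(\Sigma+\pi),\qquad R=-HP,\qquad Q=-m_\rho R-\alpha aP-(\nabla\alpha\cdot P)m.$$
Note that $|Q|+|R|\lesssim|P|$, and that $-R_\rho(0)=H_*b_*^{-1}H_*^t$ is positive definite.

For $z=(r,\phi,\varsigma)$ and a cell $\square_p$ in the quadrant $\{t,x\ge0\}$, we set
$$n_p(z)=\|r\|_{L^\infty_tL^1_x}+\|\phi\|_{L^\infty_tL^2_x}+\|\phi_x\|_{L^2_tL^1_x}+\|\varsigma\|_{L^2_tL^2_x},\qquad\|W\|_p=n_p(W_t)+\|W_x\|_{L^\infty_tL^1_x}.$$
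All norms are taken on $\square_p$. On the other cells we set $n_p=0$.

A solution with values near $u^*$ is *regular* if $W$ and $\|W\|_p$ are bounded on bounded time intervals. In that case, on each cell, $\Phi_x\in L^\infty_tL^2_x$, $\theta_t\in L^2_tL^\infty_x$, and $\Phi$ is Hölder continuous. The component $\rho$ may jump. We set
$$\mathcal M=\|W\|_{L^\infty}+\sup_l\sum_j\|W\|_{(l,j)}.$$

The *size* of data satisfying $\theta_0(0)=\theta_b(0)$ is
$$\|W_0\|_{L^\infty}+\operatorname{TotVar}\rho_0+\sum_j\|\partial_x\Phi_0\|_{L^2(I_j)}+\|u_b\|_{L^\infty}+\operatorname{TotVar}u_b+\operatorname{TotVar}\dot\theta_b.$$
The *$\varepsilon$-size* is the size of $(u_0(\varepsilon\,\cdot),u_b(\varepsilon\,\cdot))$. If the data have size $\delta_0$, then (2.3) shows that $(u(t),u_b(t+\cdot))$ has size $\lesssim\mathcal M+\delta_0$.

To *mollify* $BV$ data, take the function equal to $u_0(x)$ for $x>0$ and to $u_b(-x)$ for $x<0$. Convolve it with a smooth kernel supported in $[-\varepsilon,\varepsilon]$, and read off the two data. This changes them by $O(\varepsilon)$ in $L^1$ and gives the bound on the $\varepsilon$-size stated in §1.

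### 2.3. Application to the Navier–Stokes equations

Let $\mathsf v$ be the velocity, $\mathsf T$ the temperature, and $\mathcal U$ minus the physical entropy density. Let $m$ consist of momentum and total energy. Then $\theta=(\mathsf v/\mathsf T,-1/\mathsf T)$, $\alpha=\mathsf v$ and $g=0$. If the viscosity $\mathsf d$ and the heat conductivity $\mathsf k$ are positive smooth functions of density and temperature, then
$$b=\mathsf T\begin{pmatrix}\mathsf d&\mathsf d\mathsf v\\\mathsf v^t\mathsf d&\mathsf v^t\mathsf d\mathsf v+\mathsf k\mathsf T\end{pmatrix}\tag{2.4}$$
is positive definite. Hypothesis 3 holds for a polytropic gas; see [BS2, §2.3].

### 2.4. Application to the MHD equations

Let $\mathsf w$ and $\mathsf b$ be the transverse velocity and magnetic field. Let $\mathsf b_1\ne0$ be the constant longitudinal field.

With positive resistivity, $\theta$ and $b$ are as above, with $\mathsf v$ replaced by $(\mathsf v,\mathsf w,\mathsf b)$ and $\mathsf d$ a positive diagonal matrix. With zero resistivity, $\mathsf v$ is replaced by $(\mathsf v,\mathsf w)$ and $\mathsf b$ becomes part of $\rho$. Its flux $\mathsf v\mathsf b-\mathsf b_1\mathsf w$ has the form required by Hypothesis 2. In both cases $\alpha=\mathsf v$, and Hypothesis 3 holds when $\mathsf b^*\ne0$; see [BS2, §2.4].

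## 3. Estimates at the viscous scale

Until §8 we take $\varepsilon=1$. The three lemmas below provide the local theory and show that a solution is controlled by its mollification. They are proved in §9. For $BV$ solutions of the Navier–Stokes equations on the line at fixed viscosity, see [LY].

Let $\chi_0(x)=\min(x^+,1)$, and let $\Pi$ be the convolution in $x$ with symbol $e^{-\xi^2/2}$. Consider two regular solutions $W$ and $W'$. We allow a bounded source $\mathsf f$ on the right-hand side of the equation for $u'$. We set
$$z=(r,\phi,\varsigma)=W-W',\qquad Z=\Pi\big(\chi_0(u-u')\big),\qquad\phi_b=\theta_b-\theta_b',$$
and extend $z$ and $Z$ by zero for $t<0$. For $p=(l,j)$ in the quadrant, let
$$d_p=\|\mathsf f\|_{L^\infty(\square_p)}+1_{l=0}\big(\|r(0)\|_{L^1(I_j)}+\|\phi(0)\|_{L^2(I_j)}\big)+1_{j=0}\big(\|\rho_b-\rho_b'\|_{L^1(I_l)}+\|\phi_b\|_{W^{1,1}(I_l)}\big).$$

**Lemma 3.1.** *Write $n=n(z)$.*

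*i) $n_p\lesssim\sum_{t_q\le t_p}e^{C(t_p-t_q)-|x_p-x_q|/4}\,d_q$. The constants depend on bounds for the two solutions.*

*Suppose now that $|W|$, $|W'|$, $\|W\|_p$, $\|W'\|_p\le\delta$, with $\delta$ small. Then:*

*ii) $|r|\le r_1+r_2$, where on each cell $\|r_1\|_{L^\infty_tL^2_x}\lesssim\omega*n$ and $\|r_2\|_{L^\infty_tL^1_x}\lesssim\omega*(\delta n+d)$;*

*iii) $n\lesssim\omega*\big(\|Z\|_{L^1(\square)}+d\big)$.*

**Lemma 3.2.** *Data of sufficiently small size $\delta_0$ give a regular solution on $[0,1]$, with $\mathcal M\lesssim\delta_0$.*

We set $U=\Pi(\chi_0u)$ for $t\ge0$, and $U(t)=U(0)$ for $t<0$.

**Lemma 3.3.** *If the data have size $\delta_0$ and $\mathcal M$ is small, then*
$$\mathcal M\lesssim\delta_0+\sup_t\|U_x(t)\|_{L^1}+\sup_l\sum_jn_{(l,j)}(W_t).$$

## 4. Reduction to scalar equations

In §§4–7 we consider a solution with data of size $\delta_0\le\delta$ and with $\mathcal M\le\delta$ on $[0,T]$. By Lemma 3.2 it extends to $[0,T+1]$ with $\mathcal M\lesssim\delta$. In this section we derive an equation for $U$, diagonalize it, and estimate its residual.

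### 4.1. An auxiliary solution on the line

Let $F(u)=f(u)-D(u)u_x$. We reconstruct a smooth function $\bar u$ from $U$ by solving
$$\bar u_t+F(\bar u)_x+\eta\Pi^2\bar u=\eta\Pi U\qquad\text{on }\Omega.\tag{4.1}$$
This feedback device is borrowed from data assimilation [AOT]. Let
$$\mathcal L=\partial_t+\partial_xDF(\bar u)+\eta\Pi^2,$$
and let $\mathcal L_0$ be the same operator with $\bar u=0$.

**Lemma 4.1.** *Fix $\eta\in\,]0,1]$ and a large integer $s_0$. For small $\delta$, equation (4.1) has a unique solution that is $O(\delta)$ together with its $x$-derivatives up to order $2s_0$. The solutions corresponding to $U$ and $U'$ satisfy*
$$[\bar u-\bar u']^\infty\lesssim\omega*\|U-U'\|_{L^1(\square)}.\tag{4.2}$$
*For $|s|\le s_0$, solutions of $\mathcal Ly=0$ decay like $Ce^{-\gamma t}$ in the norm $\|e^{-\gamma\sqrt{1+(x-x_0)^2}}\,y\|_{H^s}$, uniformly in $x_0$ and in the starting time.*

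*Proof.* We use Kawashima's energy method [Ka]. Suppose first that $\mathcal L_0y=0$, with $y=(r,\phi)$. For small $c_0>0$, (2.1) gives
$$\frac d{dt}\Big(\|y\|_{H^s}^2+c_0\langle r_x,H_*\phi\rangle_{H^{s-1}}\Big)\le-c\big(\|r\|_{H^s}^2+\|\phi\|_{H^{s+1}}^2\big).$$
Indeed, the viscosity controls $\phi_x$ in $H^s$, the cross term controls $H_*^tr_x$ in $H^{s-1}$, and $\eta\Pi^2$ controls the low frequencies.

Now write $\mathcal Ly=0$ in terms of the variations of $(\rho,\theta)$, and conjugate with the weight. We obtain the same system, perturbed by terms with coefficients $O(\delta+\gamma)$. The equation for $r$ acquires terms in $r,\phi,\phi_x$ and a *scalar* multiple of $r_x$. The latter loses no derivative, by the usual commutator estimate. The equation for $\phi$ acquires terms in $r,r_x,\phi,\phi_x,\phi_{xx}$, which are bounded in $H^{s-1}$. All these terms are absorbed by the dissipation. This proves the decay.

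In the variables $(\rho,\theta)$, equation (4.1) has the same structure, and so does the equation for the difference of two solutions. With the Moser inequalities, the same computation gives an a priori bound $C\|U\|_{L^\infty}$ in uniformly local Sobolev spaces. It also gives (4.2) and uniqueness. For compactly supported $U$, existence follows from the local theory in [Ka] and the a priori bound. The general case follows by truncation and (4.2). ∎

Constant $U$ gives $\bar u=U$. The map $U\mapsto\bar u$ is causal and commutes with translations. In particular, $\partial\bar u=\eta\mathcal L^{-1}\Pi\,\partial U$ for $\partial=\partial_t$ and $\partial=\partial_x$. We define the *flux operator*
$$\Theta=A-\partial_x+\mathcal K,\qquad\mathcal K=\eta\,\Pi\big(DF(\bar u)-A+\partial_x\big)\mathcal L^{-1}\Pi.\tag{4.3}$$

### 4.2. Diagonalization

Let $\mathfrak A$ be the Banach algebra of causal integral operators on $\Omega$, with norm
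$$\|K\|_{\mathfrak A}=\sum_{k,k'\le20}\Big\|\,e^{\gamma|h|}\sup_{p-q=h}|\partial_{x_p}^k\partial_{x_q}^{k'}K(p,q)|\,\Big\|_{(L^1\cap L^\infty)(dh)}.$$
We write $K_t=[\partial_t,K]$ and $K_x=[\partial_x,K]$.

**Lemma 4.2.** *For $\eta$ small, and then $\delta$ small, there are small $X,\Lambda\in\mathfrak A$, with $\Lambda$ diagonal, such that*
$$\Theta\mathcal X=\mathcal X\operatorname{diag}(\Theta_i),\qquad\mathcal X=I+X,\qquad\Theta_i=\lambda_i-\partial_x+\Lambda_i.\tag{4.4}$$
*They have the following properties.*

*a) $X$ and $\Lambda$ differ by $O(\delta)$ from convolution operators $X^0$ and $\Lambda^0$, whose Laplace–Fourier symbols vanish at $\xi=0$. Near the origin,*
$$\Lambda_i^0(\tau,\xi)=\mathrm i\xi\big(1-\mu_i+O(|\tau|+|\xi|)\big).$$
*The symbol $\tau+\mathrm i\xi(\lambda_i-\mathrm i\xi+\Lambda_i^0)$ has no zero with $\operatorname{Re}\tau\ge0$ and $\xi\in\mathbb R$, except the origin.*

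*b) For $K=X$ and $K=\Lambda$ there is a bilinear kernel $\mathcal B$ such that, for both $\partial=\partial_t$ and $\partial=\partial_x$,*
$$[\partial,K]y(p)=\iint\mathcal B(p,q,q')\big((\mathcal X^{-1}\partial U)(q),y(q')\big)\,dq\,dq'.$$
*The kernel and its $x_p$-derivatives up to order 20 are $O(e^{-2\gamma_1(|p-q|+|p-q'|)})$, where $\gamma_1>0$ depends only on $\eta$.*

*Proof.* **Step 1: $\mathcal K$ is small.** By Lemma 4.1 and the resolvent identity, $\mathcal K$ differs by $O(\delta)$ in $\mathfrak A$ from
$$\mathcal K^0=\eta(I-B)\partial_x\Pi^2\mathcal L_0^{-1}.$$
The two factors $\Pi$ absorb the loss of derivatives. At time $t$, the Fourier transform of the kernel of $\mathcal K^0$ is
$$\eta(I-B)\,\mathrm i\xi\,e^{-\xi^2}\exp(-\eta te^{-\xi^2})\exp\big(-t(\mathrm i\xi A+\xi^2B)\big).$$
Away from $\xi=0$, the last factor is $O(e^{-ct})$ by Hypothesis 3. Near $\xi=0$ it is a sum of analytic projections multiplied by $\exp(-\mathrm it\lambda_i\xi-t\mu_i\xi^2(1+O(\xi)))$.

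We remove the phase $e^{-\mathrm it\lambda_i\xi}$ from each term and use $\|g\|_{L^1}^2\lesssim\|\hat g\|_{L^2}\|\hat g'\|_{L^2}$. The kernel and its $x$-derivatives then have $L^1_x$ norm at most $C\eta e^{-c\eta t}(1+t)^{-1/2}$, with $c,C$ independent of $\eta$. Hence $\|\mathcal K^0\|_{\mathfrak A}\le C\sqrt\eta$ when $\gamma=0$. The norm is finite for some $\gamma>0$ by Lemma 4.1. By interpolation it is at most $2C\sqrt\eta$ for small $\gamma$.

**Step 2: solution of (4.4).** For off-diagonal $X$, equation (4.4) is equivalent to
$$\Lambda=\operatorname{diag}(\mathcal K+\mathcal KX),\qquad(\lambda_i-\lambda_{i'})X_{ii'}-(X_{ii'})_x=(X\Lambda-\mathcal K-\mathcal KX)_{ii'}\quad(i\ne i').\tag{4.5}$$
The map $X\mapsto X_x$ generates the simultaneous translations of $x_p$ and $x_q$, which are isometries of $\mathfrak A$. Integrating these translations against an exponential inverts the left-hand side, with norm at most $|\lambda_i-\lambda_{i'}|^{-1}$. The contraction principle therefore solves (4.5), with Lipschitz dependence on $\mathcal K$.

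For $\mathcal K=\mathcal K^0$ the solution consists of convolutions. The symbol of $\mathcal K^0$ vanishes at $\xi=0$, and near the origin it equals $\mathrm i\xi(I-B+O(|\tau|+|\xi|))$. This gives the first two claims in a).

For the last claim, put $\mathsf H=\tau+\mathrm i\xi A+\xi^2$, $\mathsf L=\tau+\mathrm i\xi A+\xi^2B$ and $\mathsf p=\eta e^{-\xi^2}$. The symbol of $\partial_t+\partial_x(A-\partial_x+\mathcal K^0)$ is
$$\mathsf H+\mathsf p(\mathsf L-\mathsf H)(\mathsf L+\mathsf p)^{-1}=(\mathsf H+\mathsf p)\,\mathsf L\,(\mathsf L+\mathsf p)^{-1}.$$
By Hypothesis 3 it is invertible at the points in question.

**Step 3: proof of b).** We differentiate (4.3), using the formula for $\partial\bar u$ and
$$[\partial,\mathcal L^{-1}]=-\mathcal L^{-1}\partial_xD^2F(\bar u)(\partial\bar u,\cdot)\mathcal L^{-1}.$$
We get $[\partial,\mathcal K]=\int\mathcal K^q\,\partial U(q)\,dq$, where the operators $\mathcal K^q$ do not depend on the choice of $\partial$. By Lemma 4.1, $e^{\gamma|\cdot-q|/2}\mathcal K^q$ is bounded in the norm of $\mathfrak A$ with rate $\gamma/2$.

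Equation (4.5) commutes with translations. Hence $[\partial,X]$ and $[\partial,\Lambda]$ solve its linearization, with datum $[\partial,\mathcal K]$. This linear equation is also a contraction in the weighted norm just described. Solving it for each $q$ and writing $\partial U=\mathcal X(\mathcal X^{-1}\partial U)$ proves b). ∎

From now on $\eta$ is fixed.

### 4.3. The residual

Let $\overline W$ be the triple associated with $\bar u$, and let $G=U_t+\Theta U_x$. By (4.1) and (4.3),
$$\begin{aligned}G&=U_t+AU_x-U_{xx}+\partial_x\Pi\big(F(\bar u)-A\bar u+\bar u_x\big)\\&=(\partial_t+A\partial_x-\partial_x^2+\eta\Pi^2)(U-\Pi\bar u).\end{aligned}\tag{4.6}$$
In particular, $G_t=U_{tt}+(\Theta U_t)_x$. We set
$$\mathcal M_b=\delta_0+\sup_pe^{-\kappa x_p}n_p(W)\lesssim\delta.$$

**Lemma 4.3.** *a) There are $c_j\ge0$ with $\sum c_j\lesssim\delta_0$ such that, for $l\ge0$,*
$$[G]_{(l,j)}\lesssim\mathcal M_be^{-\gamma|j|}+e^{-\gamma l}c_j.\tag{4.7}$$
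*Moreover, $|W-\overline W|\lesssim\delta(e^{-\gamma x}+e^{-\gamma t})$ on the quadrant.*

*b) Let $W'$ be another solution with $\mathcal M\lesssim\delta$. Suppose that, for some $\vartheta\in[0,1/T]$,*
$$|W'-\overline W|\lesssim\delta(e^{-\gamma x}+e^{-\gamma t}+\vartheta).\tag{4.8}$$
*Then*
$$[Z_t+(\Theta Z)_x]\lesssim\omega*\big(d+(e^{-\gamma x}+\delta e^{-\gamma t}+\delta\vartheta)\,n(z)\big).\tag{4.9}$$

*Proof.* a) Let $y=(\chi_0u-\bar u)1_{t>0}$ and $n=n(W-\overline W)$. Then
$$\mathcal L_0y=y(0)\delta_{t=0}+\chi_0'F(u)-\partial_x\big(\chi_0F(u)-F(\bar u)-DF(0)y\big),$$
where the last two terms are taken for $t>0$. The last bracket has the form $k+k'_x$. The $L^1$ norms of $k$ and $k'$ are $O(\delta n)$ on cells with $j\ge1$, and $O(\mathcal M_be^{-\gamma|j|})$ on the other cells.

By (4.2), applied with constant $U'$, we have $\sum_j\|y(0)\|_{L^\infty(I_j)}\lesssim\delta_0$. Denote by $\mathsf r$ any sequence of the form on the right of (4.7). Lemma 4.1 with $s=-3$ gives
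$$[\Pi y]^\infty+[\Pi y_t]\lesssim\delta\,\omega*n+\mathsf r\qquad\text{for }t>0.$$

On the half-line, $\bar u$ is a solution with source $\eta\Pi^2y$, and its boundary datum is its own trace. This trace and its time derivative are $O(\mathcal M_b)$. Lemma 3.1 iii) therefore gives $n\lesssim\delta\,\omega*n+\mathsf r$. By absorption, $n\lesssim\mathsf r$. Now (4.7) follows from (4.6).

Interpolating the bound on $n$ with the Hölder bound on $\Phi-\overline\Phi$ gives the pointwise estimate for $\Phi-\overline\Phi$. Along the characteristics of $\alpha(\theta)$, the difference $\rho-\bar\rho$ solves a damped ODE with source $O(|\Phi-\overline\Phi|+|\Pi^2y|)$. Its initial and inflow values are $O(\delta)$. This gives the remaining pointwise estimate.

b) Let $y=\chi_0(u-u')$ and $\Delta F=F(u)-F(u')$, both extended by zero for $t<0$. Then $\mathcal Ly=\eta\Pi Z+\mathsf e$, where
$$\mathsf e=y(0)\delta_{t=0}+\chi_0'\Delta F-\partial_x\big(\chi_0\Delta F-DF(\bar u)y\big).$$
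The last bracket again has the form $k+k'_x$. By Taylor's formula, the $L^1$ norms of $k$ and $k'$ on a cell are
$$\lesssim\big(1_{j=0}+\sup|W-\overline W|+\sup|W'-\overline W|\big)\,n(z).$$
Finally, (4.3) gives
$$Z_t+(\Theta Z)_x=\Pi\mathsf e-\partial_x\Pi\big(DF(\bar u)-A+\partial_x\big)\mathcal L^{-1}\mathsf e.$$
We conclude by Lemma 4.1 with $s=-3$. ∎

An *increment* is a constant multiple of a difference $W-W'$ satisfying (4.8) and $\|d\|<\infty$. The quantities $Z$ and $d$ are scaled accordingly.

For small $h$, the quotient $(W(t+h)-W(t))/h$ is an increment. It has $\vartheta=O(h)$ and, by Lemma 3.2, $\|d\|\lesssim\delta_0$. Letting $h\to0$, we see that (4.9) holds for $z=W_t$ and $Z=U_t$, with $\vartheta=0$. The corresponding sequence $d$ has $\|d\|\lesssim\delta_0$ and is supported in $\{l=0\}\cup\{j=0\}$.

## 5. Analysis of the scalar equations

Let $\mathcal P_i=\partial_t+\partial_x\Theta_i$. In §5.1 we turn $\mathcal P_i$ into a small perturbation of a heat operator. In §5.2 we prove the Kato inequality, and in §5.3 we deduce the interaction estimates.

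### 5.1. Normal form

The *diffusive variables* of the $i$-th family are $\nu t$ and $\sqrt{\nu/\mu_i}\,(x-\lambda_it)$.

**Lemma 5.1.** *There is $\gamma_0\in\,]0,1/10]$ such that, for small $\nu$, there are causal convolution operators $\mathcal R_i$ and $\mathcal N_i$ with*
$$\widetilde\Theta_i:=\Theta_i+\mathcal R_i\mathcal P_i=\lambda_i-\partial_x(\mu_i+\mathcal N_i)+(1+\partial_x\mathcal R_i)(\Lambda_i-\Lambda_i^0).\tag{5.1}$$
*In the diffusive variables, the kernel of $\mathcal N_i$ and its $x$-derivatives up to order 20 are bounded by $C\sqrt\nu\,e^{-5\gamma_0|p|}$, with $C$ independent of $\nu$. The kernel of $\mathcal R_i$ is integrable against $e^{5\gamma_0|p|}$. Moreover, $[\mathcal R_ig]^\infty\lesssim\omega*[g]$, with a loss of two derivatives.*

*Proof.* We work in the frame moving with speed $\lambda_i$. By Lemma 4.2 a), the constant coefficient part of $\mathcal P_i$ has symbol
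$$\mathsf P=\tau+\xi^2(\mu_i+\mathsf E),\qquad\mathsf E=1-\mu_i+\mathrm i\Lambda_i^0/\xi.$$
The function $\mathsf E$ is bounded and analytic near $\{\operatorname{Re}\tau\ge0,\ \xi\in\mathbb R\}$, and $\mathsf E(0,0)=0$.

On the tube $\operatorname{Re}\tau\ge-c\nu$, $|\operatorname{Im}\xi|\le c\sqrt\nu$ we have
$$|\mathsf P+\nu|\ge c(\nu+|\tau|+|\xi|^2).$$
Near the origin this follows from $\mathsf E(0,0)=0$. Near infinity it holds because $\xi\Lambda_i^0$ is bounded. In between it holds because $\mathsf P$ has no zeros.

Put $\mathsf G=\nu/(\mathsf P+\nu)$, and define
$$\mathcal R_i=\nu^{-1}\mathrm i\xi\,\mathsf E\,(\mathsf G+\dots+\mathsf G^{20}),\qquad\mathcal N_i=\mathsf E\,\mathsf G^{20}.$$
Then $\mathcal R_i\mathsf P=\mathrm i\xi\mathsf E(1-\mathsf G^{20})$, which gives (5.1).

In the diffusive variables the tube does not depend on $\nu$. On it, the symbol of $\mathcal N_i$ is $O(\sqrt\nu(1+|\tau|+|\xi|^2)^{-19})$. Shifting contours gives the kernel bound.

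Finally, $\mathsf G-\nu(\tau+\xi^2+\nu)^{-1}$ is integrable in $(\operatorname{Im}\tau,\operatorname{Re}\xi)$ throughout the tube. So the kernel of $\mathsf G$ is a damped heat kernel plus a bounded, exponentially decaying function. The kernel of $\Lambda_i^0/\xi$ is a primitive in $x$ of an exponentially decaying kernel with zero mean. The claims on $\mathcal R_i$ follow. ∎

To suppress the region $x<0$ we introduce
$$\chi(x)=(1+e^{-4\kappa x})^{-1},\qquad\widehat\Theta_i=\chi\widetilde\Theta_i\chi^{-1}=\lambda_i-\partial_x(\mu_i+\mathcal N_i)+\mathcal V_i.$$
We have $\chi(x)/\chi(y)-1=(1-\chi(x))(e^{4\kappa(x-y)}-1)$. Hence $\mathcal V_i$ is the sum of a multiplication operator and an integral operator, both of size
$$C\big(\delta+\kappa(1-\chi(x))\big),\qquad\text{with $C$ independent of $\kappa$.}\tag{5.2}$$

An *$i$-pair* is a function $\mathbf Z=(Y,J)$ on $\Omega$ that vanishes for $t<0$ and has $\sum_p[\mathbf Z]_p<\infty$. Its *error* is the sequence
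$$\sigma=[Y_t+(\widehat\Theta_iY)_x]+[J_t+(\widehat\Theta_iJ)_x]+[J-\widehat\Theta_iY]^\infty.$$
Thus a pair with small error consists of an approximate solution and its flux, and the flux is again an approximate solution.

**Proposition 5.2.** *Let $\nu$, $\kappa$ and $\delta$ be small.*

*a) Every $i$-pair satisfies $\sup_t\|\mathbf Z(t)\|_{L^1}\lesssim\|\sigma\|$.*

*b) Let $\mathbf Z$ be an $i$-pair and $\mathbf Z'$ an $i'$-pair. If $i\ne i'$, then*
$$\iint e^{-\gamma_1|p-q|}\,|\mathbf Z(p)|\,|\mathbf Z'(q)|\,dp\,dq\lesssim\|\sigma\|\|\sigma'\|.$$
*If $i=i'$, then*
$$\iint e^{-\gamma_1|p-q|}\,|\mathbf Z(p)\otimes\mathbf Z'(q)-\mathbf Z'(p)\otimes\mathbf Z(q)|\,dp\,dq\lesssim\|\sigma\|\|\sigma'\|.$$

*c) Let $o_j=\int_{\Omega\cap\{x\in I_j\}}|\mathbf Z|$. Suppose that $\sigma\le\sigma^1+\sigma^2$, where*
$$\sum_pe^{\kappa|x_p|}\sigma^1_p+\sum_je^{-\kappa|j|}o_j\le\mathcal I,\qquad\|\sigma^2\|\le\mathcal D.$$
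*Then $o_j\lesssim e^{C\delta j}(\mathcal I+(1+j)\mathcal D)$ for $j\ge0$. If $\lambda_i<0$, then $o_j\lesssim e^{-\kappa j}\mathcal I+\mathcal D$.*

### 5.2. A Kato inequality for pairs

In this subsection we work in the diffusive variables, $T$ is any real number, and constants depend only on $\gamma_0$.

Let $\mathcal T=-\partial_x-\partial_x\mathcal N+\mathcal V$. Here $\mathcal N$ is a causal integral operator, and $\mathcal V$ is the sum of such an operator and a multiplication operator. We assume that the kernels are bounded by $\epsilon_0e^{-4\gamma_0|p-q|}$ and the multiplier by $\epsilon_0$, together with six $x$-derivatives.

Let $\mathbf Z=(Y,J)$, where $Y$ and $J$ take values in $\mathbb R$ or $\mathbb R^2$. We assume that $\mathbf Z$ vanishes for $t<0$ and that its suprema over cells are summable. Suppose that
$$\mathbf Z_t+(\mathcal T\mathbf Z)_x\qquad\text{and}\qquad J-\mathcal TY$$
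are bounded, together with three $x$-derivatives, by a function $s\in L^1(\Omega)$ satisfying $s(p)\le e^{\gamma_0|p-q|}s(q)$. Define
$$M(p)=\max\Big\{\frac{s(p)}{\epsilon_0},\ \sup_{q\in\Omega}e^{-\gamma_0|p-q|}|Y(q)|\Big\},$$
$$\mathcal O=\{|Y|<M\},\qquad\mathcal O'=\mathcal O\cup\{|J|\ge|Y|/2\}.$$

**Lemma 5.3.** *Let $\epsilon_0$ be small. Then $|\mathbf Z|+|\nabla\mathbf Z|\lesssim M$. Moreover, there are functions $a_1,a_2=O(\epsilon_0)$ such that*
$$\int_{t=T}\varphi|\mathbf Z|\,dx-\int_\Omega|\mathbf Z|\big(\varphi_t+a_1\varphi_x+(1+a_2)\varphi_{xx}\big)+c\int_{\mathcal O'}\varphi M\le\frac C{\epsilon_0}\int_\Omega\varphi s\tag{5.3}$$
*for every bounded $\varphi>0$ with $|\nabla\varphi|\le\epsilon_0\varphi$ and $|\varphi_{xx}|\le\varphi$. At each point, $|a_1|$ is at most a constant times the size of $\mathcal V$ there.*

*Proof.* We have $M(p)\le e^{\gamma_0|p-q|}M(q)$. Interior estimates for the heat equation give $|\partial_x^kY|\lesssim M$ for $k\le3$. The hypotheses then give
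$$|\mathbf Z|+|\nabla\mathbf Z|+|\mathbf Z_{xx}|\lesssim M,\qquad Y_x=-J+O(\epsilon_0M),\qquad Y_t=-J_x+O(\epsilon_0M).\tag{5.4}$$
Put
$$e=(e_1,e_2)=\frac{\mathbf Z}{|\mathbf Z|},\qquad\Delta=\int_{\{\mathbf Z\ne0\}}\varphi|\mathbf Z||e_x|^2.$$
The quantity $\Delta$ is the dissipation in the Kato inequality for the heat equation. We show that it controls all the nonlocal errors.

**Step 1: points of $\mathcal O$ lie near points where the flux is large.** Let $p\in\mathcal O$ with $M(p)>s(p)/\epsilon_0$. The supremum defining $M(p)$ is attained at some $q\ne p$, and $M(q)=|Y(q)|$. On the segment from $q$ to $p$ we have $|Y(p')|\le e^{-\gamma_0|p'-q|}|Y(q)|$. By (5.4), it follows that
$$|J(q)|+|J_x(q)|\ge\gamma_0M(q)/2.$$
Since $|\nabla J|+|J_{xx}|\lesssim M$, we have $|J|\ge cM$ on a set of measure at least $c$ within distance 1 of $q$. On this set $|e_2|\ge2c_1$, for a constant $c_1\in\,]0,1/5]$.

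Put $\varrho=(|e_2|-c_1)^+$. We have shown that, for every $p\in\mathcal O$,
$$M(p)\lesssim\frac{s(p)}{\epsilon_0}+\int e^{-\gamma_0|p-q|}\varrho^2|\mathbf Z|(q)\,dq.$$
Consequently,
$$\int_{\mathcal O}\varphi M\lesssim\int\varphi\varrho^2|\mathbf Z|+\epsilon_0^{-1}\int\varphi s.\tag{5.5}$$

**Step 2: a large flux forces dissipation.** We expand the identity $\int\partial_x(\varphi\varrho^2\,Y\cdot e_2)=0$ and use the formula for $Y_x$ in (5.4). This gives
$$c_1^2\int\varphi\varrho^2|\mathbf Z|\lesssim\int\varphi\varrho|\mathbf Z||e_x|+\epsilon_0\int\varphi\varrho^2M.$$
Outside $\mathcal O$ we have $M\le|\mathbf Z|$, and on $\mathcal O'\setminus\mathcal O$ we have $\varrho\ge1/5$. The Cauchy–Schwarz inequality and (5.5) therefore give
$$\int_{\mathcal O'}\varphi M\lesssim\Delta+\epsilon_0^{-1}\int\varphi s.\tag{5.6}$$

**Step 3: the nonlocal oscillation of the direction.** By mollification, choose $\widetilde M$ with $M/2\le\widetilde M\le2M$ and with derivatives $O(M)$. Let $E=\psi(|\mathbf Z|/\widetilde M)\,e$, where $\psi$ is smooth, vanishes on $[0,1/8]$ and equals 1 on $[1/4,\infty[$. Then $E=e$ near $\Omega\setminus\mathcal O$, and $E_t,E_x,E_{xx}$ are bounded. Put
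$$\operatorname{Osc}(p)=\int e^{-3\gamma_0|p-q|}|E(q)-E(p)|\,dq.$$

Let $p\notin\mathcal O$. The component of $\mathbf Z(q)$ orthogonal to $e(p)$ has length at most $|\mathbf Z(q)|\,|E(q)-E(p)|$. Hence the components orthogonal to $e(p)$ of $\partial_x^k\mathcal N\mathbf Z$ ($k\le2$) and of $\partial_x^k\mathcal V\mathbf Z$ ($k\le1$) are
$$O\big(\epsilon_0M(\operatorname{Osc}+|e_x|)\big).\tag{5.7}$$
Projecting the equation for $\mathbf Z$ onto the orthogonal complement of $e$, we obtain
$$|E_t-E_{xx}|\lesssim|E_x|+\epsilon_0\operatorname{Osc}+s/M+1_{\mathcal O}.$$

We next use the parabolic Poincaré inequality
$$\int\varphi M\operatorname{Osc}^2\lesssim\int\varphi M\big(|E_x|^2+|E_t-E_{xx}|^2\big).$$
To prove it, let $\bar E$ be a mollification of $E$ in $x$ at scale 1. Then $|E-\bar E|$ and $|\nabla\bar E|$ are bounded by local averages of $|E_x|+|E_t-E_{xx}|$. Integrate $\nabla\bar E$ along the segment from $p$ to $q$, and note that $\varphi M$ changes there by a factor at most $e^{2\gamma_0|p-q|}$.

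Combining the last two displays with (5.6), we get
$$\int\varphi M\big(\operatorname{Osc}^2+|E_x|^2\big)\lesssim\Delta+\epsilon_0^{-1}\int\varphi s.\tag{5.8}$$

**Step 4: conclusion.** The Kato inequality for the heat operator gives
$$|\mathbf Z|_t-|\mathbf Z|_{xx}+|\mathbf Z||e_x|^2\le E\cdot\big((\mathcal N\mathbf Z)_{xx}-(\mathcal V\mathbf Z)_x\big)+C\epsilon_0M1_{\mathcal O}+s.$$
We multiply by $\varphi$ and integrate. After integration by parts, the first term on the right becomes
$$\int\big(\varphi_{xx}\,E\cdot\mathcal N\mathbf Z+\varphi_x\,E\cdot\mathcal V\mathbf Z\big)+\int E_x\cdot\big(\varphi_x\,\mathcal N\mathbf Z-\varphi\,(\mathcal N\mathbf Z)_x+\varphi\,\mathcal V\mathbf Z\big).$$
Where $E\ne0$ we have $M\le16|\mathbf Z|$. We may therefore write $E\cdot\mathcal V\mathbf Z=a_1|\mathbf Z|$ and $E\cdot\mathcal N\mathbf Z=a_2|\mathbf Z|$, with $a_1,a_2$ as in the statement.

Outside $\mathcal O$, the vector $E_x$ is orthogonal to $e$. By (5.6), (5.7) and (5.8), all remaining terms on the right are at most $C\epsilon_0\Delta+C\int\varphi s$. For small $\epsilon_0$, the term $\Delta/2$ is left on the left-hand side. A last use of (5.6) gives (5.3). ∎

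### 5.3. Proof of Proposition 5.2

We fix $\epsilon_0$ as in Lemma 5.3. We then choose $\nu$, $\kappa$ and $\delta$ so that $(\mu_i\nu)^{-1/2}(\widehat\Theta_i-\lambda_i)$, in the diffusive variables, is an admissible operator $\mathcal T$. Accordingly, we replace $J$ by $(\mu_i\nu)^{-1/2}(J-\lambda_iY)$.

In these variables, let $s(p)=C\sum_qe^{-\gamma_0|p-q|}\sigma_q$. We subtract from $\mathbf Z$ the function
$$(\partial_t-\partial_x^2+1)^{-1}\big(\mathbf Z_t+(\mathcal T\mathbf Z)_x\big).$$
This function and its $x$-derivatives are $O(s)$. For $C$ large, the new pair satisfies the hypotheses of Lemma 5.3. A correction of size $O(s)$ does not affect a), b) or c).

Part a) is (5.3) with $\varphi=1$ and with $T$ replaced by any earlier time.

**Part b) with $i=i'$.** For fixed $q$, consider
$$\mathbf Z^q(p)=\mathbf Z(p)\otimes\mathbf Z'(q)-\mathbf Z'(p)\otimes\mathbf Z(q).$$
Its rows $Y^q,J^q$ satisfy the hypotheses of Lemma 5.3, with $s^q=s\,|\mathbf Z'(q)|+s'\,|\mathbf Z(q)|$. We apply (5.3) with $\varphi=\operatorname{sech}(\epsilon_0(t_p-t_q))$ and integrate in $q$. The function $|\mathbf Z^q(p)|$ is symmetric in $(p,q)$, while $\varphi_t$ is antisymmetric. So the term containing $\varphi_t$ vanishes. By a),
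$$\int dq\int_{\mathcal O'_q}\varphi M^q\lesssim\|\sigma\|\|\sigma'\|.$$

The matrix $\mathbf Z^q(q)$ is antisymmetric, so $|Y^q(q)|=|J^q(q)|$. Since $|\nabla\mathbf Z^q|\lesssim M^q$, the set $\mathcal O'_q$ contains all points of $\Omega$ within a fixed distance of $q$. Hence $\int M^q(q)\,dq\lesssim\|\sigma\|\|\sigma'\|$.

Finally, $|\mathbf Z^q(p)|\lesssim e^{\gamma_0|p-q|}M^q(q)$. In the original variables this growth rate is $O(\sqrt\nu)$, which is less than $\gamma_1/2$. The claim follows.

For the remaining claims we return to the original variables. There (5.3) gives
$$-\int|\mathbf Z|\big(\varphi_t+(\lambda_i+a_1)\varphi_x+\mu_i(1+a_2)\varphi_{xx}\big)\lesssim\int\varphi s,\tag{5.9}$$
where $|a_2|\le1/2$ and $a_1$ is bounded by (5.2). All weights with $|\nabla\varphi|+|\varphi_{xx}|\le10\kappa\varphi$ are allowed.

**Part b) with $\lambda_i>\lambda_{i'}$.** Take
$$\varphi=\operatorname{sech}\big(\kappa(t_p-t_q)\big)\,\big(2-\tanh\kappa(x_p-x_q)\big).$$
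Apply (5.9) to $\mathbf Z$ in the variable $p$, and integrate against $|\mathbf Z'(q)|\,dq$. Do the same with the roles exchanged, and add. The time derivatives cancel. For small $\kappa$ and $\delta$, the left-hand side is at least
$$c\kappa\iint|\mathbf Z(p)||\mathbf Z'(q)|\operatorname{sech}\big(\kappa(t_p-t_q)\big)\operatorname{sech}^2\big(\kappa(x_p-x_q)\big).$$
The right-hand side is $\lesssim\|\sigma\|\|\sigma'\|$ by a).

**Part c).** If $\lambda_i\ne0$, take $\varphi=(1+e^{\kappa(x-j)\operatorname{sign}\lambda_i})^{-1}$. Then (5.9) gives $o_j\lesssim\int\varphi s$. Both bounds follow, since $\varphi\le1$, and $\varphi\le e^{\kappa(x-j)}$ when $\lambda_i<0$.

If $\lambda_i=0$, take $\varphi=\kappa^{-1}$ for $x\le-1$ and $\varphi_{xx}=1_{I_{-1}}-1_{I_j}$. Then $0\le\varphi_x\le1$ and $\varphi\lesssim1+\min(|x|,j)$. By (5.2) and (5.9),
$$o_j\lesssim\mathcal I+(1+j)\mathcal D+\delta\sum_{0\le j'\le j}o_{j'}.$$
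The discrete Gronwall lemma concludes the proof. ∎

From now on $\nu$ and $\kappa$ are fixed, and small enough for the uses below.

## 6. Boundary analysis

In this section we show that an increment cannot spend a long time near the boundary. We define $\zeta,J,v,w$ by
$$Z=\mathcal X\zeta,\qquad J_i=\Theta_i\zeta_i,\qquad U_x=\mathcal Xv,\qquad U_t=\mathcal Xw.$$
For an increment $z$, and for $z=W_t$, we set
$$\mathcal S(z)=\sup_l\sum_jn_{(l,j)}(z),\qquad\mathcal I(z)=\sum_pe^{-\kappa x_p}n_p(z),$$
$$\mathcal J(z)=\sum_{i,i'}\iint e^{-\gamma_1|p-q|}\Big(|w_{i'}(p)\zeta_i(q)+v_{i'}(p)J_i(q)|+|v_{i'}(p)\zeta_i(q)-\zeta_{i'}(p)v_i(q)|\Big)dp\,dq,$$
$$\mathcal D(z)=\|d\|+\mathcal J(z)+\delta\,\mathcal S(z).$$
These quantities are finite by Lemma 3.1 i).

**Lemma 6.1.** *The function $\chi(\zeta_i,J_i)$ is an $i$-pair. It satisfies the hypothesis of Proposition 5.2 c), with bounds $C\mathcal I(z)$ and $C\mathcal D(z)$. Moreover, $\|(1-\chi)(\zeta,J)\|_{L^1(\Omega)}\lesssim\mathcal I(z)$.*

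*Proof.* From (4.4) and the definition of $J_i$ we get
$$\mathcal X(\zeta_t+J_x)=Z_t+(\Theta Z)_x-(X_t\zeta+X_xJ),$$
$$\mathcal P_iJ_i=\Theta_i\mathcal P_i\zeta_i+(\Lambda_{i,t}\zeta_i+\Lambda_{i,x}J_i).$$
By Lemma 4.2 b), the cell norms of the last bracket in each line have sum $\lesssim\mathcal J$. In (4.9), the term $\omega*(e^{-\gamma x}n)$ is of type $\sigma^1$, and the other terms have sum $\lesssim\|d\|+\delta\mathcal S$. So $\mathcal P_i\zeta_i$ and $\mathcal P_iJ_i$ satisfy the required bounds.

Next, we have
$$\partial_t+\partial_x\widetilde\Theta_i=(1+\partial_x\mathcal R_i)\mathcal P_i,\qquad J_i-\widetilde\Theta_i\zeta_i=-\mathcal R_i\mathcal P_i\zeta_i.$$
Multiplication by $\chi$ creates only the additional sources $\chi'\widetilde\Theta_i\zeta_i$ and $\chi'\widetilde\Theta_iJ_i$. These are of type $\sigma^1$, because $\chi'\lesssim e^{-4\kappa|x|}$ and $[\zeta]+[J]\lesssim\omega*n$. The last inequality also gives the remaining claims, since $1-\chi\le e^{-\kappa x}$. ∎

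By Proposition 5.2 and Lemma 3.1 iii), every increment satisfies
$$\mathcal S\lesssim\mathcal I+\mathcal D,\qquad\sum_ln_{(l,j)}\lesssim e^{C\delta j}\big(\mathcal I+(1+j)\mathcal D\big).\tag{6.1}$$
It remains to estimate $\mathcal I$.

**Proposition 6.2.** *For small $\delta$, every increment satisfies $\mathcal I\lesssim\mathcal D$.*

The proof rests on a Liouville theorem.

**Lemma 6.3.** *Let $y=(r,\phi)$ solve $y_t+Ay_x=By_{xx}$ for $t<0$ and $x>0$. Assume that:*

- *$y$ and $\phi_x$ are bounded in $L^2$, uniformly on cells;*
- *$\phi=0$ at $x=0$, and also $r=0$ at $x=0$ if $\alpha_*>0$;*
- *for every $i$ with $\lambda_i<0$, the $L^1$ norm on cells of $\big((I+X^0)^{-1}\Pi\chi_0y\big)_i$ tends to zero as $x\to\infty$.*

*Then $y=0$.*

*Proof.* After a causal mollification in time, we may assume that all time derivatives of $y$ satisfy the same bounds. The equations then show that $b_*\phi_x-H_*^tr$ and $\alpha_*r$ are locally $H^1$. This justifies the identity
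$$\tfrac12\partial_t|y|^2+\partial_x\big(\tfrac12y\cdot Ay-\phi\cdot b_*\phi_x\big)+\phi_x\cdot b_*\phi_x=0.\tag{6.2}$$
At $x=0$, the flux in (6.2) equals $\frac12\alpha_*|r|^2\le0$.

**Step 1: $y$ is steady.** Let $\varphi=e^{(t-x)/\ell}$ with $\ell$ large, and put $\mathsf a_k=\|\varphi\,\partial_t^ky\|_{L^2}=O(\ell)$. Applying (6.2) to $\partial_t^ky$ gives
$$\|\varphi\,\partial_t^k\phi_x\|_{L^2}\lesssim\ell^{-1/2}\mathsf a_k.$$

Write $\equiv$ for equality modulo linear combinations of $\phi_x$ and its derivatives. The second equation gives $H_*^tr_{xx}\equiv0$, so $r_{xx}\equiv0$. The first then gives $r_{tt}\equiv\alpha_*^2r_{xx}\equiv0$. Hence $\phi_{ttt}\equiv-H_*^tr_{xtt}\equiv0$.

It follows that averages of $y_{ttt}$ against a smooth bump in $x$ are controlled by finitely many time derivatives of $\phi_x$. The Poincaré inequality on unit intervals then controls $\phi_{ttt}$ and $\phi_{tttt}$. It also controls $r_{ttt}$, because
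$$(H_*^tr-b_*\phi_x)_x=-\phi_t-A_2\phi_x.$$
Thus, for a fixed $k_0$,
$$\mathsf a_{k+3}\lesssim\ell^{-1/2}(\mathsf a_k+\dots+\mathsf a_{k+k_0}).$$
Three iterations give $\mathsf a_9=O(\ell^{-1/2})$. Letting $\ell\to\infty$, we get $\partial_t^9y=0$. Since $y$ is bounded on cells, it does not depend on $t$.

**Step 2: $y=0$.** By (6.2), $\phi_x\in L^2(0,\infty)$. The function $H_*^tr+A_2\phi-b_*\phi_x$ is constant. Hence, along a sequence $x_n\to\infty$, the translates $y(x_n+\cdot)$ converge locally to a constant $y_\infty$.

The operator $X^0$ annihilates constants. So $y_\infty$ has no component with $\lambda_i<0$. Integrating (6.2), we find
$$\tfrac12y_\infty\cdot Ay_\infty-\tfrac12\alpha_*|r(0)|^2+\int_0^\infty\phi_x\cdot b_*\phi_x=0.$$
Each of the three terms is nonnegative. Therefore $\phi=0$, $y=y_\infty\in\ker B$, and $Ay_\infty=0$. Hypothesis 3 gives $y=0$. ∎

*Proof of Proposition 6.2.* Suppose the claim is false. Then there are $\delta_k\to0$, times $T_k$, and increments $z_k$ with $\mathcal I(z_k)=1$ and $\mathcal D(z_k)\to0$.

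By Lemma 3.1 iii), $\int e^{-\kappa|x|}|Z_k|\ge c$. By (6.1), large values of $|x|$ contribute little to this integral, uniformly in $k$. So there are a bounded sequence $x_k$ and a component of $Z_k(\cdot,x_k)$ whose $L^1$ norm in time is at least $c$. Let $\mathsf s_k(t)$ be the sign of this component. For $t\le0$, define
$$y_k(t,x)=\int_0^{T_k}\mathsf s_k(t')\,(r_k,\phi_k)(t'+t,x)\,dt',\qquad\bar Z_k(t,x)=\int_0^{T_k}\mathsf s_k(t')\,Z_k(t'+t,x)\,dt'.$$
Then $|\bar Z_k(0,x_k)|\ge c$.

The cell norms of these averages are bounded by the column sums in (6.1). For each fixed column, the upper limit of these sums is bounded by a constant independent of the column.

We have $|\partial_x\phi_k|\lesssim|z_k|$. By Lemma 3.1 ii), both $y_k$ and the $x$-derivative of its second component are sums of two sequences. One is bounded in $L^2_{\rm loc}$ and the other tends to zero in $L^1_{\rm loc}$, up to the boundary. In particular, no mass concentrates at $x=0$.

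A subsequence therefore converges weakly to a function $y$ satisfying the first hypothesis of Lemma 6.3. The second component of $y$ has zero trace, since $\|d\|\to0$.

Up to errors $O(\delta_kn)$, the difference of the conserved variables is $(r_k,\phi_k)$, and the difference of the fluxes is $(A-B\partial_x)(r_k,\phi_k)$. Hence $y$ solves the constant coefficient system. If $\alpha_*>0$, the difference of the fluxes $f_1$ at $x=0$ has $L^1$ norm $O(\|d\|)$. So in this case the first component of $y$ also has zero trace.

The functions $\bar Z_k$ are locally equi-Lipschitz, by the equation. They converge locally uniformly on $\{t\le0\}$ to $\Pi\chi_0y$. Thus $y\ne0$.

Finally, $\zeta=(I+X^0)^{-1}Z+O(\delta\,\omega*n)$. The last estimate of Proposition 5.2 c) therefore gives the third hypothesis of Lemma 6.3. That lemma yields $y=0$, a contradiction. ∎

## 7. Proof of Theorem 1.1

The components $v_i$ do not directly give pairs with finite error uniformly in $T$, because a steady boundary layer acts as a permanent source. We first subtract this layer. We set
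$$\mathcal E=\delta_0+\mathcal S(W_t)+\mathcal I(W_t)+\mathcal J(W_t).$$
Integration in time gives $\mathcal M_b\lesssim\mathcal E$.

**Lemma 7.1.** *For $t>0$ we have $v_i=V_i+O(\mathcal Ee^{-\kappa|x|})$, where $(V_i,-\chi w_i)$ is an $i$-pair with $\|\sigma\|\lesssim\mathcal E$.*

*Proof.* **Step 1: splitting the residual.** Let $\psi$ be smooth, equal to 0 on $]-\infty,0]$ and to 1 on $[1,\infty[$. Put $G_b=\psi(t-x)\,G\,1_{t>0}$. We use (4.7), the estimate (4.9) for $G_t$, and $[G]^\infty\lesssim[G]+[G_t]$. They give
$$[G_b]\lesssim\mathcal Ee^{-2\kappa x},\qquad\sum_pe^{\kappa x_p}[\partial_tG_b]_p+\sum_p[G1_{t>0}-G_b]^\infty_p\lesssim\mathcal E.\tag{7.1}$$
Indeed, $x\le t$ on the support of $G_b$, while $x\ge t-1$ on the support of the remainder.

Let $g=\mathcal X^{-1}G_b$ and $v^+=v1_{t>0}$. By (4.4), $w_i+\Theta_iv_i=(\mathcal X^{-1}G)_i$. From $U_{xt}=U_{tx}$ we get $\mathcal X(v_t-w_x)=X_xw-X_tv$. By Lemma 4.2 b), the cell norms of the last expression have sum $\lesssim\mathcal J(W_t)$. For $t<0$, the functions $v$ and $G$ are steady, with $L^1_x$ norms $O(\delta_0)$. Therefore
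$$w_i+\Theta_iv_i^+=g_i+\mathsf e_i,\qquad\partial_tv_i^+-\partial_xw_i=\mathsf e_i',\qquad\sum_p\big([\mathsf e]^\infty_p+[\mathsf e']_p\big)\lesssim\mathcal E.$$
By (5.1),
$$\widetilde\Theta_iv_i^+=-w_i+(1+\partial_x\mathcal R_i)(g_i+\mathsf e_i)+\mathcal R_i\mathsf e_i'.$$

**Step 2: the layer.** We solve $\widetilde\Theta_i\beta_i=(1+\partial_x\mathcal R_i)g_i$. We work with cell norms that are summable, or bounded, after multiplication by $e^{\kappa x}$ or $e^{2\kappa x}$.

On these spaces, $(\lambda_i-\mu_i\partial_x)^{-1}$ has norm $O(1/\kappa)$. For $\lambda_i=0$ it is the operator $\mu_i^{-1}\int_x^\infty$. The operator $\partial_x(\lambda_i-\mu_i\partial_x)^{-1}$ has norm bounded independently of $\kappa$ and $\nu$. Since $\mathcal N_i=O(\sqrt\nu)$ and $\Lambda_i-\Lambda_i^0=O(\delta)$, a Neumann series inverts $\widetilde\Theta_i$. Thus $\beta$ vanishes for $t<0$, and $[\beta]\lesssim\mathcal Ee^{-2\kappa x}$.

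We now differentiate the equations for $g$ and $\beta$ in time. By Lemma 4.2 b), the commutator terms are $O(\mathcal Ee^{-2\kappa x}\,\omega*n(W_t))$. Together with (7.1) and $\mathcal E\lesssim1$, this gives
$$\sum_pe^{\kappa x_p}[\beta_t]_p\lesssim\mathcal E.$$
In particular, $|\beta|\lesssim\mathcal Ee^{-\kappa x}$. The bound $\mathcal E\lesssim1$ holds in the application below, and we assume it here.

**Step 3.** Let $V_i=\chi(v_i^+-\beta_i)$. Then
$$\widehat\Theta_iV_i+\chi w_i=\chi\big((1+\partial_x\mathcal R_i)\mathsf e_i+\mathcal R_i\mathsf e_i'\big),\qquad\partial_tV_i-(\chi w_i)_x=\chi\mathsf e_i'-\chi\partial_t\beta_i-\chi'w_i.$$
The equation for $\chi w_i$ is given by Lemma 6.1 with $z=W_t$. Hence $\|\sigma\|\lesssim\mathcal E$.

Finally, $v-V=\chi\beta+(1-\chi)v$ for $t>0$, and $|v|\lesssim\mathcal M_be^{\kappa x}$. This gives the pointwise bound. ∎

### 7.1. The a priori estimate

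Assume that $\mathcal M+\mathcal E\le\delta$, and let $z$ be an increment. We claim that
$$\mathcal J(z)\lesssim\mathcal E\,\big(\mathcal I(z)+\mathcal D(z)\big).\tag{7.2}$$

In the definition of $\mathcal J$, replace $v,w,\zeta,J$ by $V,\chi w,\chi\zeta,\chi J$. By Lemmas 6.1 and 7.1, this changes $\mathcal J$ by $O(\mathcal E(\mathcal I(z)+\mathcal S(z)))$. The values of $v$ at negative times contribute $O(\delta_0\mathcal S(z))$. Both amounts are acceptable by (6.1).

The terms with $i\ne i'$ are bounded by the first estimate of Proposition 5.2 b). For $i=i'$ we drop the index and the factors $\chi$, and write
$$w(p)\zeta(q)+V(p)J(q)=\big(w(p)\zeta(q)-\zeta(p)w(q)\big)+\big(V(p)J(q)-\zeta(p)(-w)(q)\big).$$
The first bracket is an entry of the matrix in Proposition 5.2 b), for the pairs $(w,\Theta_iw)$ and $(\zeta,J)$. The second bracket is an entry of that matrix for the pairs $(V,-w)$ and $(\zeta,J)$. So is $V(p)\zeta(q)-\zeta(p)V(q)$. This proves (7.2).

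Combining (6.1), Proposition 6.2 and (7.2), we get $\mathcal D\lesssim\|d\|+\delta\mathcal D$. For small $\delta$, every increment therefore satisfies
$$\mathcal S(z)+\mathcal I(z)+\mathcal J(z)\lesssim\|d\|.\tag{7.3}$$

### 7.2. Global existence and the total variation bound

We apply (7.3) to $(W(t+h)-W(t))/h$ and let $h\to0$. By lower semicontinuity, $\mathcal E\lesssim\delta_0$. Lemma 7.1 and Proposition 5.2 a) then give $\sup_t\|U_x(t)\|_{L^1}\lesssim\delta_0$. By Lemma 3.3, we have proved the implication
$$\mathcal M+\mathcal E\le\delta\quad\Longrightarrow\quad\mathcal M+\mathcal E\le C\delta_0,$$
with $C$ independent of $T$. We now fix $\delta$.

For $T=1$ and $\delta_0$ small, the hypothesis holds by Lemma 3.2. Suppose that the conclusion holds on $[0,T]$. Lemma 3.2 extends the solution to $[0,T+1]$, with $\mathcal M\lesssim\delta_0$. All our operators are causal, so $\mathcal E$ increases by at most $C\mathcal M$. The hypothesis therefore holds on $[0,T+1]$, provided $\delta_0$ is small independently of $T$.

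By induction the solution is global. After rescaling we obtain (1.3) and the bound on the size at time $t$. Uniqueness follows from Lemma 3.1 i).

### 7.3. Stability

We join two sets of data by a path with parameter $s\in[0,1]$. Fix $K$ so large that $P_\theta-Kb^{-1}$ has negative definite symmetric part near the origin. We interpolate linearly the functions $\rho_0$, $\rho_b$, $\theta_b$ and $\Upsilon=\Sigma_0+K\theta_0$. We then define $\theta_0^s$ by the damped ODE
$$\partial_x\theta_0^s=P(\rho_0^s,\theta_0^s,\Upsilon^s-K\theta_0^s),\qquad\theta_0^s(0)=\theta_b^s(0).$$

Differentiating in $x$ shows that these data have size $\lesssim\delta_0$. Differentiating in $s$ shows that the length of the path, measured by $\|d\|$ on $[0,T]$, is
$$\lesssim\|u_0-u_0'\|_{L^1}+\|u_b-u_b'\|_{L^1(0,T)}+\delta_0.$$
Here we used $\|\Upsilon-\Upsilon'\|_{L^1}\lesssim\|u_0-u_0'\|_{L^1}+\delta_0$.

Fix $T$ with $t\le T\le t+1$. By Lemma 3.1 i) and (4.2), $\overline W$ depends uniformly continuously on $s$. By Lemma 4.3 a), the differences along a sufficiently fine partition of the path are increments. Summing (7.3) over the partition and rescaling gives (1.4). ∎

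## 8. Proof of the convergence results

The operations below, such as mollifying, truncating and restarting, multiply the size of the data by a bounded factor. We take the original data so small that Theorem 1.1 applies throughout.

### 8.1. Localization

By Lemma 3.1 i), there is a speed $\hat\lambda$ beyond which the influence of the data is exponentially small in $1/\varepsilon$. We take $\hat\lambda$ larger than all characteristic speeds. For $I=\,]x_1,x_2[$, let $I^t=\,]x_1+\hat\lambda t,x_2-\hat\lambda t[$. In norms, these intervals are intersected with $\mathbb R_+$. As $\varepsilon\to0$,
$$\|u^\varepsilon(t)-u'^{\,\varepsilon}(t)\|_{L^1(I^t)}\lesssim\|u_0-u_0'\|_{L^1(I)}+1_{0\in I}\|u_b-u_b'\|_{L^1(0,t)}+o(1).\tag{8.1}$$
To see this, first mollify both sets of data, at cost $O(\varepsilon)$ by (1.4). Then truncate them outside $I$, using Lemma 3.1 i). Finally, apply (1.4) again.

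Lemma 3.1 i) also allows us to send the boundary to $-\infty$. So Theorem 1.1 and (8.1) hold on the line as well.

A *limit solution* is an $L^1_{\rm loc}$ limit of viscous solutions along some sequence $\varepsilon_n\to0$. By (1.3) and Helly's theorem, every sequence has a convergent subsequence, and the limit solves (1.2). Applying (8.1) to translates in $x$, we see that every limit solution satisfies
$$\operatorname{TotVar}\big(u(s+t);I^t\big)\lesssim\operatorname{TotVar}\big(u(s);I\big)\qquad\text{for }I\subset\mathbb R_+.\tag{8.2}$$

### 8.2. Admissible jumps and traces

An *elementary solution* is one of the following:

- a constant, or a single jump moving with constant speed, on the line;
- a constant on the half-line, together with a constant boundary datum.

We call it *admissible* if it is a limit solution for these data.

**Lemma 8.1.** *An admissible elementary solution is the limit along every sequence $\varepsilon_n\to0$, for all data of small size converging to its data.*

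*Proof.* By (8.1) it suffices to consider mollified data. Let $\mathsf u$ be the corresponding solution with $\varepsilon=1$. Let $\mathsf e(t)$ be its $L^1$ distance from the elementary solution. By scaling and finite speed, admissibility means $\liminf_{t\to\infty}\mathsf e(t)/t=0$. We must prove that the full limit is zero.

Fix $t\ge1$. Let $\mathsf u_j$ be the translate of $\mathsf u$ that starts at time $jt$ on the line of the jump, or on the boundary. At time $(j+1)t$, the data of $\mathsf u_j$ and $\mathsf u_{j+1}$ are at distance at most $\mathsf e(t)+C$. By (1.4) and a telescoping sum,
$$\mathsf e(kt+s)\lesssim k\,(\mathsf e(t)+1)+t\qquad\text{for }0\le s\le t.$$
Hence $\limsup_{t'\to\infty}\mathsf e(t')/t'\lesssim(\mathsf e(t)+1)/t$ for every $t\ge1$. The claim follows. ∎

Let $u$ have bounded variation in $x$, uniformly in $t$, and be Lipschitz in time with values in $L^1$. We use the structure and trace theorems for $BV$ functions [AFP, §§3.7–3.8]. They show that, for a.e. $s$ and every $x\ge0$, the blow-ups of $u$ at $(s,x)$ converge to an elementary solution. At $x=0$ this is the trace, with boundary datum $u_b(s)$. By the Lipschitz bound, the convergence holds on each time slice.

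**Lemma 8.2.** *Let $u$ be such a function. Assume that it is a weak solution of (1.2) with small total variation, and that it satisfies (8.2). Assume also that, for a.e. $s$, all its blow-ups are admissible. Then the viscous solutions with data converging to those of $u$ converge to $u$. The same holds on the line.*

*Proof.* We follow the scheme of [Br, Chapter 9]. Fix a sequence $\varepsilon_n\to0$. By a diagonal argument and (8.1), we may assume that the viscous solutions converge for all small initial data and all starting times. This defines an evolution operator $S_{s,t}$ for the boundary datum $u_b$.

By Theorem 1.1, this operator is $L$-Lipschitz and satisfies $S_{s,t}=S_{s',t}S_{s,s'}$. The error formula [Br, Theorem 2.9] gives
$$\|u(t)-S_{0,t}u(0)\|_{L^1}\le L\int_0^t\liminf_{h\to0^+}\frac{\|u(s+h)-S_{s,s+h}u(s)\|_{L^1}}h\,ds.$$
We show that the integrand vanishes at every time $s$ at which all blow-ups are admissible.

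Let $\tilde u(s+h)=S_{s,s+h}u(s)$. Given $\vartheta>0$, choose points $0=x_0<\dots<x_k$ such that $u(s)$ has variation $\vartheta_I\le\vartheta$ on each complementary interval $I$.

At $(s,x_j)$, every blow-up limit of $\tilde u$ is a limit solution with the same data as the blow-up of $u$. The two coincide by Lemma 8.1. So the sets $|x-x_j|\le\hat\lambda h$ contribute $o(h)$.

On $I^h$, for small $h$, both functions have variation $O(\vartheta_I)$ by (8.2). They also stay within $O(\vartheta_I)$ of a constant $u_I$. Their difference $y$ vanishes at time $s$, and $y_t+Df(u_I)y_x$ has mass $O(\vartheta_I^2)$ per unit time. So these sets contribute at most $Ch\sum_I\vartheta_I^2\le Ch\vartheta$.

Since $\vartheta$ is arbitrary, $u(t)=S_{0,t}u(0)$. The sequence was also arbitrary, so the whole family converges. ∎

### 8.3. Proof of Theorem 1.2

Let $u$ be any limit solution. It satisfies (8.2). Its blow-ups are limit solutions, by scaling and a diagonal argument, so they are admissible. By Lemma 8.2 the whole family converges to $u$. By (8.1) the limit depends only on $(u_0,u_b)$. The estimates pass to the limit.

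It remains to check the entropy inequality. Let $\mathcal Q$ be the entropy flux. By Hypothesis 2, the function $\mathcal Q_0=\mathcal Q-\alpha\,\mathcal U-\theta\cdot\pi$ depends only on $\theta$. For $\varepsilon=1$, the entropy identity therefore reads
$$\mathcal U_t+\big(\alpha\,\mathcal U+\mathcal Q_0(\theta)-\theta\cdot\Sigma\big)_x=-\theta_x\cdot b\theta_x.$$
In this form $\rho$ is differentiated only along the characteristics of $\alpha$. The identity thus holds for regular solutions. Its flux equals $\mathcal Q-\theta\cdot b\theta_x$. Rescaling and letting $\varepsilon\to0$ gives $\mathcal U_t+\mathcal Q_x\le0$. ∎

### 8.4. Proof of Theorem 1.3

By [BS2, Theorem 1.1], the solution constructed there is a self-similar weak solution with small total variation. Its trace is related to $u_b$ as in part b) of our statement. We also use two features of the construction; see [BS2, §§4–7] and [Bi, §3].

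1. Each discontinuity, including the one of speed zero at the boundary, joins the ends of a short Lipschitz curve $u(\tau)$. Let $\mathsf c$ be its speed. There is an open set of parameters on each component of which the curve is the orbit of a traveling wave of speed $\mathsf c$, oriented like the discontinuity. Almost everywhere outside this set, $(Df(u)-\mathsf c)\,du/d\tau=0$.
2. The boundary layer has small total variation. Indeed, it is the sum of a reparametrized arc of small length and of small exponentially decaying terms.

For a traveling wave, or a boundary layer, the function $\Sigma-(\alpha-\mathsf c)m$ is constant. By (2.3), such a profile of small variation is a regular solution with data of small size. Rescaling it shows that the corresponding elementary solution is admissible.

Consider a discontinuity as in feature 1. On each component of the open set, replace the curve by its value at one endpoint. With $\tau$ as space variable, suitably oriented, we obtain a weak solution $\Psi(x-\mathsf ct)$ on the line. Each of its jumps has a traveling wave profile. By Lemma 8.2 it is a limit solution. Shrinking it to a single jump shows that the original discontinuity is admissible.

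At the boundary, $(\underline u,u_b)$ is admissible by feature 2. Consider the steady function equal to $\underline u$ on $]0,h[$ and to the trace on $]h,\infty[$. By Lemma 8.2 it is a limit solution. Letting $h\to0$ shows that the trace, with boundary datum $u_b$, is admissible.

A self-similar function that is constant for $x>\hat\lambda t$ satisfies (8.2). Lemma 8.2 now proves a).

For general data and a.e. $t$, the pair $(u(t,0^+),u_b(t))$ is admissible. By Lemma 8.1 and part a), the solution of [BS2] with these data is the constant $u(t,0^+)$. The description of its trace gives b). ∎

## 9. Proof of Lemmas 3.1, 3.2 and 3.3

### 9.1. Proof of Lemma 3.1

**Step 1: the transport equation.** We subtract the equations for $\rho$ and $\rho'$, and write $\alpha=\alpha(\theta)$. This gives
$$|r|_t+(\alpha|r|)_x+c|r|\le C\big(|\phi|+|\varsigma|+|\phi||\rho'_x|+|\mathsf f|\big).\tag{9.1}$$
Here $c$ is a real constant. It is positive for small solutions, because $-R_\rho(0)$ is positive definite.

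At $x=0$ we have $\alpha^+|r|\lesssim|u_b-u_b'|$. This is clear when both boundary data give inflow. If only $u_b$ does, it follows from $\alpha(\theta_b)\le\alpha(\theta_b)-\alpha(\theta_b')$.

Integrating (9.1) against exponential weights bounds $r$ in $L^\infty_tL^1_x$. It also bounds the trace $|\alpha r|(t,0)$ in $L^1_t$.

To prove ii), let $r_1$ solve (9.1) with equality, with zero data and with source $C(|\phi|+|\varsigma|)$. Let $r_2=(|r|-r_1)^+$. A weighted $L^2$ estimate for $r_1$ and a weighted $L^1$ estimate for $r_2$ give the claim.

**Step 2: a corrector for the parabolic equation.** The equation for $\phi_x$ contains $r$, which is controlled only in $L^1$. We remove this term by setting
$$\Xi(t,x)=\int_0^xe^{y-x}\big[P(\rho(t,y),\Phi'(t,x))-P(\rho'(t,y),\Phi'(t,x))\big]dy,\qquad\psi=\phi-\Xi-e^{-x}\phi_b.$$
Then $\psi(t,0)=0$.

To compute $\Xi_t$, note that every smooth function $K(\rho)$ satisfies
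$$K(\rho)_t+(\alpha K(\rho))_y=DK\,R+(\nabla\alpha\cdot P)K.$$
The right-hand side is a smooth function of $W$. We subtract the corresponding identity for $\rho'$ and integrate by parts in $y$.

Write $\tilde g=e^{-|\cdot|}*|g|$, with convolution in $x$. From (2.3) we obtain
$$\varsigma=b\psi_x+k_0,\qquad a\psi_t-(b\psi_x+k_0)_x=k_1+k_2,$$
where
$$\begin{aligned}|k_0|&\lesssim|\phi|+|\Xi|+\tilde r|\Phi'_x|+e^{-x}|\phi_b|,\qquad|\Xi|\lesssim\tilde r,\\|k_1|&\lesssim e^{-x}\big(|\alpha r|(t,0)+|\phi_b|+|\dot\phi_b|\big),\\|k_2|&\lesssim|z|+\tilde z+(|r|+|\phi|)|\theta'_t|+\tilde r|\Phi'_t|+|\mathsf f|+\tilde{\mathsf f}.\end{aligned}$$

We multiply by $\varpi^2\psi$, where $\varpi=e^{-|x-j|}$. The derivative $a_t$ has bounded mass on unit intervals. It is handled by the inequality $\|g\|_{L^\infty}^2\lesssim\|g\|_{L^2}\|g\|_{H^1}$, as is $k_2$. On any interval $[t_0,t_0+\tau]$ with $\tau\le1$, we get
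$$\begin{aligned}\|\varpi\psi\|_{L^\infty_tL^2_x}+\|\varpi\psi_x\|_{L^2_tL^2_x}\lesssim{}&\|\varpi\psi(t_0)\|_{L^2}+\|\varpi k_0\|_{L^2_tL^2_x}\\&+\|\varpi k_1\|_{L^1_tL^2_x}+\tau^{1/4}\|\varpi k_2\|_{L^2_tL^1_x}.\end{aligned}\tag{9.2}$$

**Step 3: proof of i).** Let $n_j$ and $d_j$ be defined on $[t_0,t_0+\tau]\times I_j$, with $t_0$ as initial time. Recall that $\Phi'_x\in L^\infty_tL^2_x$, $\theta'_t\in L^2_tL^\infty_x$ and $\Phi'_t\in L^2$. So $k_0$ is bounded in terms of $\tau^{1/2}n$ and $d$, and $k_2$ in terms of $n$ and $d$. Step 1 bounds $r$ and $k_1$ in terms of $\tau^{1/2}n$ and $d$. Since $|\phi_x|\lesssim|z|$, we conclude that
$$n_j\lesssim\sum_{j'}e^{-|j-j'|/2}\big(d_{j'}+\tau^{1/4}n_{j'}\big).$$
We absorb the last term for small $\tau$ and iterate in time. This proves i).

**Step 4: proof of iii).** Divide the time axis into intervals of length $\tau$. For each of them we apply (9.2), starting from a time in the preceding interval at which $\|\varpi\psi\|_{L^2}$ is below its mean. For the first interval we start from $t=0$. Summing, and using $\|\Phi'_x\|_{L^\infty_tL^2_x}\lesssim\delta$, we obtain
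$$\|\varsigma\|_{L^1_tL^2_x(\square)}\lesssim\omega*\Big((\tau^{1/4}+\delta)n+\tau^{-1/2}\big(\|(\phi,\Xi)\|_{L^2(\square)}+d\big)\Big).\tag{9.3}$$

We next estimate $(\phi,\Xi)$ by compactness. By ii), we may write $r=r^1+r^2$ with $|r^1|\le r_1$ and $|r^2|\le r_2$. Up to errors $O(\omega*(\delta n+d))$,
$$\Xi=P_\rho(0)\int_0^xe^{y-x}r^1\,dy,\qquad Z=\Pi\chi_0(r^1,\phi).$$
At a fixed time, consider the norm
$$\sum_{j'}e^{-|j-j'|/2}\big(\|r^1\|_{L^2(I_{j'})}+\|\phi\|_{BV(I_{j'})}\big).$$
On its unit ball, the map $(r^1,\phi)\mapsto(\phi,\int_0^xe^{y-x}r^1dy)$ is compact into $L^2(I_j)$. The function $\Pi\chi_0(r^1,\phi)$ is analytic, and it vanishes on $I_j$ only if $(r^1,\phi)=0$.

The usual contradiction argument gives an Ehrling inequality. It is uniform in $j$, since the argument also works along sequences $j\to\infty$. We integrate it in time and interpolate with the $L^\infty_tL^2_x$ bound. For every $\vartheta>0$ we get
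$$\|(\phi,\Xi)\|_{L^2(\square)}\le\omega*\Big(\vartheta n+C_\vartheta\big(\|Z\|_{L^1(\square)}+\delta n+d\big)\Big).\tag{9.4}$$

By (9.3), choosing first $\tau$ and then $\vartheta$, a bound of the form (9.4) also holds for $\|\varsigma\|_{L^1_tL^2_x}$. By (9.1) with $c>0$, it holds for $\|r\|_{L^\infty_tL^1_x}$.

Finally, we apply i), starting from a time in the preceding row of cells at which the weighted $L^2$ norms of $\phi$ are below their mean. For the first row we start from $t=0$. This gives a bound of the form (9.4) for $n$ itself. Choosing $\vartheta$ and then $\delta$ small, we conclude by absorption. ∎

### 9.2. The variation of the transported components

Let $\rho$ solve the last equation of (2.3) along backward characteristics, for a given small $\Phi$. Let $I_j(s)$ be the $Cs$-neighborhood of $I_j$. We claim that
$$\begin{aligned}\operatorname{TotVar}(\rho(t);I_j)\lesssim{}&\int_0^te^{-c(t-s)}\operatorname{TotVar}\big(\Phi(s);I_j(t-s)\big)ds+e^{-ct}\operatorname{TotVar}\big(\rho_0;I_j(t)\big)\\&+e^{-\gamma j}\big(\delta_0+\min(t,1)\|W\|_{L^\infty}\big).\end{aligned}\tag{9.5}$$

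Take points $x_1<x_2<\cdots$ in $I_j$. Follow their characteristics backward until the times $t_1\ge t_2\ge\cdots$ at which they first meet $\{x=0\}$ or $\{t=0\}$. On $[t_k,t]$, compare the damped ODEs along the $k$-th and $(k+1)$-th characteristics. Summing over $k$ gives the first two terms of (9.5), together with the differences at the times $t_k>0$.

If both characteristics start on the boundary, the difference at time $t_k$ is at most
$$|\rho_b(t_k)-\rho_b(t_{k+1})|+C\|W\|_{L^\infty}\min(1,t_k-t_{k+1}).$$
At most one pair straddles the corner, and for that pair the first term is replaced by $C\delta_0$. These differences carry the weights $e^{-c(t-t_k)}$, and $t-t_k\ge cj$. Their sum gives the last term of (9.5). The number of sign changes of $\alpha(\theta_b)$ plays no role.

### 9.3. Proof of Lemma 3.3

Let $\mathsf m$ be the right-hand side of the claimed estimate. Since $U$ vanishes at $x=-\infty$, we have $\|U\|_{L^\infty}\le\mathsf m$.

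For each cell, let $W^p$ be the constant solution with $u=U(p)$. We apply Lemma 3.1 iii) to $W-W^p$. The difference $U(q)-U(p)$ is bounded by the cell norms of $\nabla U$ along a path from $p$ to $q$. On $I_j$, the difference $u_0-U(0)$ is bounded by a sequence with sum $O(\delta_0)$. The boundary data and the cutoff $\chi_0$ contribute $O(\mathsf me^{-\gamma j})$. Hence, for every $l$,
$$\sum_jn_{(l,j)}(W-W^{(l,j)})\lesssim\mathsf m.$$

Since $P(W^p)=0$, system (2.3) gives
$$\|\Phi_x\|_{L^\infty_tL^1_x(\square_p)}+\|\Phi-\Phi^p\|_{L^\infty(\square_p)}\lesssim n_p(W-W^p)+n_p(W_t).$$
The damped ODE for $\rho$ now gives $\|W\|_{L^\infty}\lesssim\mathsf m$, and (9.5) completes the proof. ∎

### 9.4. Proof of Lemma 3.2

It suffices to construct the solution on an interval $[0,\tau]$ of fixed length, and then to iterate.

Consider the set of functions $\bar\Phi=(\bar\theta,\bar\Sigma)$ with $\bar\Phi(0)=\Phi_0$, $\bar\theta(\cdot,0)=\theta_b$ and $|\bar\theta_x|\le1$, which satisfy
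$$\sum_jn_j(0,\bar\Phi_t)\le K\delta_0,\qquad\sum_j\|\bar\Phi_x\|_{L^\infty_tL^2_x(I_j)}\le K^2\delta_0.$$
For large $K$ this set contains $\Phi_0+e^{-x}(\theta_b(t)-\theta_b(0),0)$. It is complete for the distance $\sum_jn_j$.

Given $\bar\Phi$, we define $\rho$ along characteristics, and then define $\Phi$ by a linear parabolic problem:
$$\rho_t+\alpha(\bar\theta)\rho_x=R(\rho,\bar\Phi),\qquad\theta_x=P(\rho,\bar\theta,\Sigma),\qquad a(\rho,\bar\theta)\theta_t-\Sigma_x=Q(\rho,\bar\Phi).$$
We choose $K$ large, then $\tau$ small, and then $\delta_0$ small.

By (9.5), $\sum_j\|\rho_x\|_{L^\infty_tL^1_x(I_j)}\lesssim\delta_0$. Since $\|R(W_0)\|_{L^1}\lesssim\delta_0$, the equation and Gronwall's lemma give the same bound for $\rho_t$. The constants do not depend on $K$.

To differentiate the parabolic problem in time, we first regularize it. In $P$, $a$ and $Q$, replace $\rho(t)$ by $\rho(s)$ and average over $s\in[t,t+h]$. Add to $P$ the function of $x$ that keeps the initial value of $\Sigma$ equal to $\Sigma_0$.

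The coefficients now have time derivatives in $L^2_tL^\infty_x$, and the sources have time derivatives in $L^2$. Standard linear theory gives a solution on $[0,\tau-h]$ with $\theta_t\in L^\infty_tL^2_x\cap L^2_tH^1_x$. By the definition of size, $\sum_j\|\theta_t(0)\|_{L^2(I_j)}\lesssim\delta_0$.

The time derivative of an average is a difference quotient between the two transported fields $\rho(t+h)$ and $\rho(t)$. Steps 1–3 of §9.1 therefore apply to
$$(r,\phi,\varsigma)=\big((\rho(t+h)-\rho(t))/h,\ \theta_t,\ \Sigma_t\big),$$
with $(\bar\theta,\Sigma)$ in place of $\Phi'$ in the corrector. The derivatives $\bar\Phi_t$ and $\bar\theta_{xt}$ enter only through (9.1), $k_0$ and $k_2$. So they come with a factor $\tau^{1/4}$. The terms containing the unknown are absorbed as before. We obtain
$$\sum_jn_j(0,\Phi_t)\le C\delta_0(1+\tau^{1/4}K),$$
uniformly in $h$, and we let $h\to0$.

The equations then give $\sum_j\|\Phi_x\|_{L^\infty_tL^2_x(I_j)}\le CK\delta_0$ and $|\theta_x|\le1$. Thus $\bar\Phi\mapsto\Phi$ maps our set into itself.

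The same Steps 1–3, applied to two iterates, show that this map has Lipschitz constant $C\tau^{1/4}$. Its fixed point is the required solution. ∎
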